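\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{hyperref}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}

\begin{document}
\title[Rational curves and undecidability]{The existence of rational curves is undecidable in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that, for each prime $p$, no algorithm decides whether an affine variety over $\bar\F_p$ contains a rational curve, and no algorithm decides whether a polynomial with integer coefficients has a zero in $\F_p(t)$.
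\end{abstract}
\maketitle

\section{Introduction}
Let $p$ be a fixed prime. A {\it system} is a finite set of polynomial equations with coefficients in $\F_p$. We identify it with the affine $\F_p$-scheme $X$ that it defines. For a field $k$ of characteristic $p$, we say that $X$ {\it contains a rational curve over} $k$ if $X(k(t))\neq X(k)$, i.e., if there is a nonconstant rational map $\PP^1_k\dashrightarrow X_k$. A {\it function field} over $k$ is a finitely generated extension of $k$ which is not algebraic. An element of such a field is {\it nonconstant} if it is transcendental over $k$.

Hilbert's tenth problem over $\F_p(t)$ is known to be undecidable when $t$ may appear in the coefficients. This is due to Pheidas \cite{Ph2} for odd $p$ and to Videla \cite{Vi} for $p=2$. Eisentr\"ager and Shlapentokh \cite{ES} extended it to all function fields of characteristic $p$ not containing $\bar\F_p$, and Daans \cite{Da} refined their result. Recently Pasten and Vidaux \cite{PV} showed that $\F_q[t]$ is diophantine in $\F_q(t)$, again with parameters; see also \cite{Fe}.

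Without $t$ the problem asks for curves on a constant variety, and not for sections of a fibration. Substituting a nonconstant rational function for $t$ takes solutions to solutions. Hence a system cannot single out a generator or a place of $\F_p(t)$, and it cannot tell this field from its perfect closure. The undecidability proofs just quoted all use a definition of integrality at a chosen place, so they do not apply. We prove the following.

\begin{thm}
\label{thm:main}
Let $k$ be any field of characteristic $p$.
\begin{enumerate}
\item There is no algorithm which decides whether a given system contains a rational curve over $k$.
\item Let $K$ be a function field over $k$. There is no algorithm which decides whether a given system has a solution in $K$ with nonconstant first coordinate.
\item Let $K$ be an infinite finitely generated field of characteristic $p$. There is no algorithm which decides whether a given polynomial with integer coefficients has a zero in $K$.
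\end{enumerate}
\end{thm}

Part (3) for $K=\F_p(t)$ gives a negative answer to a question of Fehm, recorded in \cite{Ty}, on the decidability of the existential theory of $\F_p(t)$ in the language of rings without parameters. Part (2) settles, for all function fields of positive characteristic, the geometric form of Hilbert's tenth problem introduced by Pheidas and Zahidi \cite{PZ}, who treated polynomial rings. Tyrrell \cite{Ty} obtained partial results, including undecidability for certain function fields of high genus, and left rational function fields open. As far as we know, part (1) was open both for $k=\F_p$ and for $k=\bar\F_p$.

The proof rests on the test that T\^an uses in \cite[Lemma 2.3]{T} to show that a unipotent group is not special: a comparison of leading terms shows that a Laurent series with a simple pole defines a nontrivial torsor. Smooth connected unipotent groups split over the perfect closure, so only the \'etale case of this test can serve here. That case is classical, and Pheidas already used it to define Frobenius orbits. Our new step is to apply it to $\Z/p$-torsors that come from points on a family of Jacobians. This gives a diophantine upper bound for the separable degree of a function (Proposition~\ref{prop:bound}), which takes the place of integrality. A suitable place is then found by averaging, and never has to be defined.

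\section{Proof of the main result}
We write $\wp(z)=z^p-z$, so that $H^1(L,\Z/p)=L/\wp(L)$ for every field $L$ of characteristic $p$. We denote by $\Pi$ the perfect closure of $\F_p(t)$. A condition on some unknowns is {\it diophantine} if there is a system, with auxiliary unknowns, which expresses it in every field of characteristic $p$. For example, $y\neq0$ and $y\in\wp(L)$ are diophantine.

\subsection{Some known results}
We will use two results from the literature. The first follows from Matiyasevich's theorem \cite{Ma} and the work of J.~Robinson \cite{Ro}, by which $\Z$ is existentially definable in $\Z[1/p]$.

\begin{prop}[{see \cite[\S 15]{Po}}]
\label{prop:H10}
There is no algorithm which decides whether a polynomial with integer coefficients has a zero with coordinates in $\Z[1/p]$.
\end{prop}

\begin{prop}[{see \cite[\S 9]{Mi} and \cite[\S 18]{Mu}}]
\label{prop:isogeny}
Let $C$ be a smooth projective geometrically connected curve over a field $L$, with Jacobian $J$. Let $P_0\in C(L)$ and let $\iota\colon C\to J$ be the map $P\mapsto[P-P_0]$. Let $C'\to C$ be a geometrically connected $\Z/p$-torsor whose fibre over $P_0$ is trivial. Then $C'$ is the pullback along $\iota$ of an isogeny $J'\to J$ of abelian varieties over $L$ with kernel $\Z/p$.
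\end{prop}

(The references work over a separably or algebraically closed field. A torsor over $C$ or $J$ with a marked point above the base point has no nontrivial automorphism, so the statement over $L$ follows by Galois descent.)

\subsection{Simple poles}
From now on we fix an integer $g\geq0$, a prime $n\neq p$ with $n\geq 8g+9$, and an irreducible polynomial $h\in\F_p[T]$ of degree $n$. Note that $h$ has no root in $\Pi$.

Until Subsection~\ref{subsec:proof}, $k$ is algebraically closed of characteristic $p$, $N$ is the function field of a smooth projective curve over $k$ of genus at most $g$, and $\Omega$ is the perfect closure of $N$. A {\it place} is a normalized discrete valuation $v$ of $N/k$. It extends uniquely to $v\colon\Omega^\times\to\Z[1/p]$. We write $N_v$ for the completion of $N$ at $v$ and $\Omega_v$ for its perfect closure. The valuation ring $O_v$ of $\Omega_v$ is strictly henselian.

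For $y\in N^\times$ let $\deg y$ be the number of poles of $y$, counted with multiplicity. If $x\in\Omega\setminus k$, then exactly one of the elements $x^{p^j}$, $j\in\Z$, lies in $N\setminus N^p$. We call it $x_0$, and we call $d(x)=\deg x_0$ the {\it separable degree} of $x$. For $x\in k$ we put $d(x)=0$.

In a perfect field $L$ we have $y^{p^j}-y\in\wp(L)$ for all $j\in\Z$. Hence
\begin{equation}
\label{eq:frob}
R(x^{p^j})\equiv R(x)\pmod{\wp(L)}\qquad(j\in\Z)
\end{equation}
for every $R\in\F_p(T)$ which is defined at $x\in L$.

The next lemma is the one-variable case of the Claim in the proof of \cite[Lemma 2.3]{T}.

\begin{lem}
\label{lem:pole}
If $y\in N$ has a simple pole at $v$, then $y\notin\wp(\Omega_v)$.
\end{lem}
\begin{proof}
Suppose that $y=z^p-z$ with $z\in\Omega_v$. Then $z$ is separable over $N_v$, so $z\in N_v$. It must have a pole. The leading term of $z^p$ cannot cancel against $z$, so $v(y)=p\,v(z)\leq-p$, a contradiction.
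\end{proof}

\begin{lem}
\label{lem:RH}
Let $x\in N\setminus N^p$. Then $N/k(x)$ is ramified at no more than $2g+2d(x)$ places of $N$. If $H\in k[T]$ is separable of degree $n$, then $H(x)$ has at least $n\,d(x)/2$ simple zeros.
\end{lem}
\begin{proof}
The extension $N/k(x)$ is separable of degree $d=d(x)$. By the Riemann--Hurwitz formula its ramification indices satisfy $\sum_v(e_v-1)\leq 2g+2d$. This gives the first statement. The function $H(x)$ has $nd$ zeros with multiplicity, and a zero $v$ has multiplicity $e_v$. Since $e_v\leq2(e_v-1)$ when $e_v>1$, the number of simple zeros is at least $nd-4g-4d\geq nd/2$.
\end{proof}

\subsection{Powers of Frobenius}
Existential definitions of Frobenius orbits go back to \cite{Ph2}; see \cite{ES}, \cite{Pa} and \cite{Da} for general function fields. We need one without parameters which is valid in $\Omega$, so we include a proof by the same method.

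\begin{defn}
For elements $x,y$ of a field $L$ of characteristic $p$, we write $x\sim y$ if $h(x)h(y)\neq0$ and
\[
\frac1{h(x)}-\frac1{h(y)}\in\wp(L),\qquad \frac{x}{h(x)}-\frac{y}{h(y)}\in\wp(L).
\]
We write $\Phi(u,w;x,y)$ for the condition
\[
xy\neq0,\qquad x\sim y,\qquad ux\sim wy,\qquad (u+1)x\sim(w+1)y.
\]
\end{defn}
Both conditions are diophantine. Their auxiliary unknowns are inverses and roots of Artin--Schreier equations, so they are algebraic over the field generated by the arguments. By \eqref{eq:frob}, the conditions
\begin{equation}
\label{eq:honest}
x\sim x^{q},\qquad \Phi(u,u^q;x,x^q)
\end{equation}
hold in $\Pi$ for all $u\in\Pi$, $x\in\Pi^\times$ and every power $q$ of $p$.

\begin{lem}
\label{lem:orbit}
Suppose that $x\sim y$ in $\Omega$. Then either $x,y\in k$, or $y=x^{p^j}$ for some $j\in\Z$.
\end{lem}
\begin{proof}
By symmetry we may assume that $d(x)\geq d(y)$, and there is nothing to prove if $x\in k$. So let $x\notin k$. By \eqref{eq:frob} we may replace $x$ by $x_0$. If $y\in k$, then $1/h(x)\in\wp(\Omega)$, which contradicts Lemmas~\ref{lem:pole} and~\ref{lem:RH}. Hence $y\notin k$, and we may replace $y$ by $y_0$. We show that $x=y$.

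Let $v$ be a simple zero of $h(x)$ at which $N/k(y)$ is unramified. The functions
\[
\alpha=\frac1{h(x)}-\frac1{h(y)},\qquad\beta=\frac{x}{h(x)}-\frac{y}{h(y)}
\]
have at most simple poles at $v$. By Lemma~\ref{lem:pole} they are regular at $v$. Thus $h(y)$ vanishes at $v$, and $y$ is regular there. Therefore $(x-y)/h(x)=\beta-y\alpha$ is regular at $v$, so $x-y$ vanishes at $v$.

Put $d=d(x)$. By Lemma~\ref{lem:RH} the number of such places is at least $nd/2-2g-2d$, which exceeds $2d$. But $x-y$ has at most $2d$ poles. Hence $x=y$.
\end{proof}

\begin{lem}
\label{lem:sync}
Suppose that $\Phi(u,w;x,y)$ holds in $\Omega$.
\begin{enumerate}
\item If $u\notin k$ and $w=u^q$ with $q=p^j$, $j\in\Z$, then $v(y)=q\,v(x)$ for every place $v$.
\item If $u,w,y/x\in k$ and $u\neq0$, $u\neq w$, then $x\in k$.
\end{enumerate}
\end{lem}
\begin{proof}
For $z\in\Omega^\times$ let $[z]\in\bigoplus_v\Z[1/p]$ be its divisor.

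(1) By Lemma~\ref{lem:orbit} there are $q_1,q_2,q_3\in p^{\Z}$ with
\[
[y]=q_1[x],\qquad[wy]=q_2[ux],\qquad[(w+1)y]=q_3[(u+1)x].
\]
Since $w+1=(u+1)^q$, we get
\[
(q-q_2)[u]=(q_2-q_1)[x],\qquad(q-q_3)[u+1]=(q_3-q_1)[x].
\]
The divisors $[u]$ and $[u+1]$ are linearly independent, so $q=q_2$ or $q=q_3$. In both cases $(q-q_1)[x]=0$, that is, $[y]=q[x]$.

(2) Suppose that $x\notin k$. Then $y=x^{p^j}$ by Lemma~\ref{lem:orbit}, and $[y]=[x]$ forces $j=0$. So $y=x$ and $ux\sim wx$. The same argument gives $wx=ux$, a contradiction.
\end{proof}

\subsection{A bound for the separable degree}
Let $C$ be the projective curve over the rational function field $\F_p(a,b)$ given by
\begin{equation}
\label{eq:C}
Y^p-Y=\frac{Z}{b-Z}-\frac{Z}{a-Z},
\end{equation}
and let $P_0$ be the point $Z=Y=0$. The right side has only simple poles, at two rational points, so $C$ is smooth and geometrically connected. Let $C'\to C$ be the $\Z/p$-cover given by
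\begin{equation}
\label{eq:cover}
W^p-W=\frac{Z}{a-Z}.
\end{equation}
It is \'etale away from $Z=a$. It is also \'etale above $Z=a$, because $\wp(W+Y)=Z/(b-Z)$ is regular there. It is geometrically connected, being the compositum of two Artin--Schreier covers of the line with different branch points. Its fibre over $P_0$ is trivial. So Proposition~\ref{prop:isogeny} gives an isogeny $J'\to J$.

We spread out these data over an open subscheme
\[
S=\{\Delta(a,b)\neq0\}\subset\A^2_{\F_p},\qquad 0\neq\Delta\in\F_p[a,b].
\]
Thus $C$ is now a smooth projective curve over $S$ with affine equation \eqref{eq:C}, $J'\to J$ is an isogeny of abelian schemes over $S$ with kernel $\Z/p$, and its pullback along $\iota\colon C\to J$ is the torsor \eqref{eq:cover}. We put $c=1+\deg\Delta$. All of this depends only on $p$.

For a field $L$ and a point $(a,b)\in S(L)$, the isogeny gives a connecting homomorphism
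\[
\delta\colon J_{a,b}(L)\to H^1(L,\Z/p)=L/\wp(L).
\]

\begin{defn}
For $a,b,x\in L$ we write $\Psi(a,b;x)$ if $\Delta(a,b)\neq0$, $x^n\neq1$, and the class of $1/(x^n-1)$ lies in $\delta(J_{a,b}(L))$.
\end{defn}

This condition is diophantine. Indeed, the isogeny and $\wp$ make $J'\times\A^1$ a $(\Z/p)^2$-torsor over $J\times\A^1$. Its quotient $E$ by the diagonal subgroup is a $\Z/p$-torsor over $J\times\A^1$, and an $L$-point $(P,\gamma)$ lifts to $E$ if and only if $\delta(P)$ is the class of $\gamma$. So $\Psi(a,b;x)$ says that $E$ has an $L$-point above $(a,b,1/(x^n-1))$. Now $E$ is of finite type over $\F_p$, and we may replace it by the disjoint union of the members of a finite affine open cover.

The curve \eqref{eq:C} has many points when $b=a^q$, because $(a-\zeta)^q=a^q-\zeta$ for $\zeta\in\F_q$. Identities of this kind are used in \cite{CHU} to find explicit points on the Legendre curve.

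\begin{lem}
\label{lem:points}
Let $u\in\Pi\setminus\F_p$ and let $m\in\Z[1/p]$ be positive. Write $nm=p^je$, where $j\in\Z$ and $e$ is an integer prime to $p$. Let $q=p^f>\deg\Delta$, with $f\geq1$ and $q\equiv1\pmod e$. Then $\Psi(u,u^q;u^m)$ holds in $\Pi$.
\end{lem}
\begin{proof}
Since $q>\deg\Delta$, the polynomial $\Delta(T,T^q)$ is nonzero. So $(u,u^q)\in S(\Pi)$. Let $\zeta$ be an $e$-th root of unity. Then $\zeta\in\F_q$ and $\zeta/(u^q-\zeta)=(\zeta/(u-\zeta))^q$. Hence
\[
P_\zeta:\qquad Z=\zeta,\qquad Y=\sum_{i=0}^{f-1}\Big(\frac{\zeta}{u-\zeta}\Big)^{p^i}
\]
is a point of $C_{u,u^q}$ over $\Pi(\zeta)$. By \eqref{eq:cover}, $\delta(\iota(P_\zeta))$ is the class of $\zeta/(u-\zeta)$.

The map $\zeta\mapsto P_\zeta$ is Galois equivariant. So $P=\sum_{\zeta^e=1}\iota(P_\zeta)$ lies in $J_{u,u^q}(\Pi)$, and it is a sum of traces, one for each Galois orbit. The map $\delta$ commutes with corestriction, which on $H^1(\cdot,\Z/p)$ is induced by the field trace. Therefore $\delta(P)$ is the class of
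\[
\sum_{\zeta^e=1}\frac{\zeta}{u-\zeta}=\frac{e}{u^e-1}.
\]
The image of $\delta$ is a subgroup and $p\nmid e$, so it contains the class of $1/(u^e-1)$. By \eqref{eq:frob} this is the class of $1/(u^{nm}-1)$.
\end{proof}

\begin{prop}
\label{prop:bound}
Suppose that $\Psi(u,w;x)$ holds in $\Omega$.
\begin{enumerate}
\item If $u\in N\setminus N^p$ and $w=u^{p^f}$ with $f\in\Z$, then $d(x)\leq c\,p^{|f|}d(u)$.
\item If $u,w\in k$, then $x\in k$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $x\notin k$. Let $B$ be the set of places $v$ such that $(u,w)\notin S(O_v)$.

{\bf Claim}: Every simple zero of $x_0^n-1$ lies in $B$.

{\it Proof of Claim}: Let $v\notin B$. Choose $P\in J_{u,w}(\Omega)$ such that $\delta(P)$ is the class of $1/(x^n-1)$. As $J$ is proper over $S$, the point $P$ extends to an $O_v$-point of $J$. This point lifts to $J'$, because $J'\to J$ is finite \'etale and $O_v$ is strictly henselian. Hence $1/(x^n-1)\in\wp(\Omega_v)$, and by \eqref{eq:frob} also $1/(x_0^n-1)\in\wp(\Omega_v)$. By Lemma~\ref{lem:pole}, $v$ is not a simple zero of $x_0^n-1$.

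The claim and Lemma~\ref{lem:RH} give $0<d(x)\leq n\,d(x)/2\leq|B|$. In case (2) the set $B$ is empty, a contradiction. In case (1) it consists of the poles of $u$ and the zeros of $\Delta(u,w)$. The latter element is a nonzero polynomial of degree at most $p^{|f|}\deg\Delta$ in $u$ if $f\geq0$, and in $w$ if $f<0$. Each of $u$ and $w$ takes any given value at no more than $d(u)$ places. Hence
\[
|B|\leq(1+p^{|f|}\deg\Delta)\,d(u)\leq c\,p^{|f|}d(u).\qedhere
\]
\end{proof}

The separable degree does not see powers of Frobenius. They are controlled by bounding $x$ and $ux$ together.

\begin{lem}
\label{lem:small}
Let $u\in N\setminus N^p$, $x\in\Omega^\times$ and $D\geq1$. Suppose that $d(x)$ and $d(ux)$ are at most $D\,d(u)$. Then there is a power $b$ of $p$ with $1\leq b\leq2D$ such that $x^b\in N$ and $\deg(x^b)\leq2D\,d(u)$.
\end{lem}
\begin{proof}
Let $b\geq1$ be the least power of $p$ with $x^b\in N$. If $b=1$, then one of $x$ and $ux$ lies in $N\setminus N^p$, and its degree is at most $D\,d(u)$. So $\deg x\leq(D+1)d(u)$.

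If $b>1$, then $x^b\notin N^p$ and $u^b\in N^p$. So $x^b$ and $(ux)^b$ both lie in $N\setminus N^p$, and their degrees are $d(x)$ and $d(ux)$. Their quotient $u^b$ has degree $b\,d(u)$, so $b\leq2D$.
\end{proof}

\subsection{The system attached to a polynomial}
Let $F$ be a polynomial with integer coefficients. In the equation $F=0$ we write each unknown as a difference of two new ones, move the negative terms to the other side, and add $1$ to both sides. We then introduce an unknown for each step in the evaluation of the two sides. This gives a finite list $\mathcal L$ of equations in unknowns $m_1,\ldots,m_r$, each of one of the forms
\[
m_i=1,\qquad m_i+m_j=m_l,\qquad m_im_j=m_l.
\]
If $F$ has a zero in $\Z[1/p]$, then $\mathcal L$ has a solution in positive elements of $\Z[1/p]$. Conversely, any solution of $\mathcal L$ in $\Z[1/p]$ gives a zero of $F$.

Let $M$ be the least integer such that
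\begin{equation}
\label{eq:M}
2^{M-3}>2(8rc)^3+1.
\end{equation}
We define a system $X_F$ with first unknown $s$, further unknowns $u,w_1,\ldots,w_M,x_1,\ldots,x_r$, and auxiliary unknowns. We write $w=w_M$. The system expresses the following conditions.
\begin{enumerate}
\item[(A)] $u=h(s)$, $u\neq0$, $u\neq w$, $u\sim w_1$, $u\sim w$, and $\Phi(u,w_1;w_\nu,w_{\nu+1})$ for $1\leq\nu<M$.
\item[(B)] $x_i\neq0$, $\Psi(u,w_1;x_i)$ and $\Psi(u,w_1;ux_i)$ for $1\leq i\leq r$.
\item[(C)] $x_i=u$ for each equation $m_i=1$ in $\mathcal L$, and $x_ix_j=x_l$ for each equation $m_i+m_j=m_l$ in $\mathcal L$.
\item[(D)] For each equation $m_im_j=m_l$ in $\mathcal L$ there are new unknowns $w',x',y,y',z,z'$ with
\begin{align*}
&u\sim w', &&\Phi(u,w';\,x_j,\,x'),\\
&\Phi(u,w;\,y,\,yw'/u), &&\Phi(u,w;\,y',\,y'x'/x_j),\\
&\Phi(u,w;\,z,\,zy/x_i), &&\Phi(u,w;\,z',\,z'y'/x_l).
\end{align*}
\end{enumerate}
Condition (D) adapts the way Pheidas \cite{Ph1} obtains multiplication from the congruence $(Q^e-1)/(Q-1)\equiv e\pmod{Q-1}$. The equations for $\sim$, $\Phi$ and $\Psi$ depend only on $p$ and $g$. So for fixed $p$ and $g$ the system $X_F$ can be computed from $F$.

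\begin{lem}
\label{lem:complete}
If $F$ has a zero in $\Z[1/p]$, then $X_F$ has a solution in $\F_p(t)$ with $s\notin\F_p$.
\end{lem}
\begin{proof}
It is enough to find such a solution in $\Pi$, since we can then raise all its coordinates to a large power of $p$. Let $(m_i)$ be a positive solution of $\mathcal L$. Put $s=t$, $u=h(t)$ and $x_i=u^{m_i}$, so that (C) holds. Choose one power $q$ of $p$ for which Lemma~\ref{lem:points} applies to all the numbers $m_i$ and $m_i+1$. Put $w_\nu=u^{q^\nu}$ and $Q=q^M$. Then (B) holds, and (A) holds by \eqref{eq:honest}.

Consider an equation $m_im_j=m_l$. Choose a positive integer $e$ with $e\equiv m_i$ modulo $(Q-1)\Z[1/p]$. Put
\[
R=Q^e,\qquad\kappa=\frac{R-1}{Q-1},\qquad\lambda=\frac{\kappa-m_i}{Q-1}.
\]
Since $\kappa\equiv e\pmod{Q-1}$, we have $\lambda\in\Z[1/p]$. We take
\[
w'=u^R,\quad x'=x_j^R,\quad y=u^\kappa,\quad y'=u^{\kappa m_j},\quad z=u^\lambda,\quad z'=u^{\lambda m_j}.
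\]
Then $yw'/u$, $y'x'/x_j$, $zy/x_i$ and $z'y'/x_l$ are the $Q$-th powers of $y$, $y'$, $z$ and $z'$. So (D) holds by \eqref{eq:honest}.
\end{proof}

\begin{lem}
\label{lem:sound}
If $X_F$ has a solution in $\Omega$ with $s\notin k$, then $F$ has a zero in $\Z[1/p]$.
\end{lem}
\begin{proof}
After applying an integral power of Frobenius to the solution, we may assume that $s\in N\setminus N^p$. By Lemma~\ref{lem:RH} the function $u=h(s)$ has at least $\deg(u)/2$ simple zeros. In particular $u\in N\setminus N^p$ and $d(u)=\deg u$.

By Lemma~\ref{lem:orbit} we have $w_1=u^{p^f}$ and $w=u^Q$, with $f\in\Z$ and $Q\in p^{\Z}$. Lemma~\ref{lem:sync}(1) gives $Q=p^{fM}$, and $f\neq0$ because $w\neq u$. Put $q=p^{|f|}\geq2$. Then $Q-1$ and $q^M-1$ generate the same ideal of $\Z[1/p]$.

We apply Proposition~\ref{prop:bound}(1) to (B), and then Lemma~\ref{lem:small} with $D=cq$. We obtain powers $b_i$ of $p$ such that
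\[
1\leq b_i\leq2cq,\qquad x_i^{b_i}\in N,\qquad\sum_v|v(x_i^{b_i})|=2\deg(x_i^{b_i})\leq4cq\,d(u).
\]
We sum over $i$ and average over the simple zeros of $u$. This gives a place $v$ with $v(u)=1$ at which the integers $a_i=v(x_i^{b_i})$ satisfy $\sum_i|a_i|\leq8rcq$. We set
\[
m_i=v(x_i)=a_i/b_i\in\Z[1/p].
\]

{\bf Claim}: $(m_i)$ is a solution of $\mathcal L$.

{\it Proof of Claim}: The equations $m_i=1$ and $m_i+m_j=m_l$ follow from (C). Consider an equation $m_im_j=m_l$ and its unknowns in (D). By Lemma~\ref{lem:orbit} we have $w'=u^R$ with $R\in p^{\Z}$. Lemma~\ref{lem:sync}(1) gives $v(x')=Rm_j$ and
\begin{align*}
(Q-1)v(y)&=R-1, &(Q-1)v(y')&=(R-1)m_j,\\
(Q-1)v(z)&=v(y)-m_i, &(Q-1)v(z')&=v(y')-m_l.
\end{align*}
The first line shows that $v(y')=m_jv(y)$. The second line then gives
\[
m_l-m_im_j=(Q-1)\big(m_jv(z)-v(z')\big)\in(q^M-1)\Z[1/p].
\]
Hence the integer $a_lb_ib_j-a_ia_jb_l$ is divisible by $q^M-1$. Its absolute value is at most $2(8rcq)^3$, which is less than $q^M-1$ by \eqref{eq:M}. So it is zero, and $m_l=m_im_j$.

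By the claim, $F$ has a zero in $\Z[1/p]$.
\end{proof}

\begin{lem}
\label{lem:vertical}
In a solution of $X_F$ in $k(t)$ with $s\in k$, all coordinates lie in $k$.
\end{lem}
\begin{proof}
We take $N=k(t)$. We have $u\in k$, so all $w_\nu$ and all $w'$ lie in $k$ by Lemma~\ref{lem:orbit}. The $x_i$ lie in $k$ by Proposition~\ref{prop:bound}(2), and then so do the $x'$ by Lemma~\ref{lem:orbit}. Since $u\neq0$ and $u\neq w$, Lemma~\ref{lem:sync}(2) shows first that $y,y'\in k$ and then that $z,z'\in k$.

Each remaining unknown is algebraic over the field generated by those above, or is a coordinate of a point of $E$ coming from a condition $\Psi$. Such a point maps to a $k(t)$-point of the abelian variety $J_{u,w_1}$ over $k$, which is constant because an abelian variety contains no rational curve. Its image in $\A^1$ is constant as well. As $E$ is finite over $J\times\A^1$, the point lies in $E(k)$.
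\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{subsec:proof}
\begin{proof}
Now $k$ is any field of characteristic $p$. In each case we show that an algorithm would decide whether $F$ has a zero in $\Z[1/p]$, contrary to Proposition~\ref{prop:H10}.

(1) Take $g=0$. If $F$ has a zero in $\Z[1/p]$, then $X_F$ contains a rational curve over $\F_p$ by Lemma~\ref{lem:complete}, and hence over $k$. Conversely, suppose that $X_F$ contains a rational curve over $k$. It gives a solution in $\bar k(t)$ whose coordinates are not all in $\bar k$. Then $s\notin\bar k$ by Lemma~\ref{lem:vertical}, and $F$ has a zero in $\Z[1/p]$ by Lemma~\ref{lem:sound}.

(2) Let $t_1,\ldots,t_e$ be a transcendence basis of $K/k$, and let $k_i\subset\bar K$ be the algebraic closure of $k(t_j:j\neq i)$. Then $N_i=Kk_i$ is the function field of a curve over $k_i$, and $\bigcap_ik_i=\bar k$. Take for $g$ the largest genus of the fields $N_i$.

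If $F$ has a zero in $\Z[1/p]$, then Lemma~\ref{lem:complete} gives a solution of $X_F$ in $\F_p(t_1)\subset K$ with $s$ nonconstant. Conversely, if $X_F$ has a solution in $K$ with $s$ nonconstant, then $s\notin k_i$ for some $i$. So Lemma~\ref{lem:sound} applies to $N_i$, and $F$ has a zero in $\Z[1/p]$.

(3) The field $K$ is a function field over $\F_p$, and the algebraic closure of $\F_p$ in $K$ is a finite field $\F_q$. An element $s\in K$ is nonconstant if and only if $(s^q-s)s'=1$ for some $s'\in K$. So by (2) no algorithm decides whether a system has a solution in $K$. Finally, choose a nonconstant polynomial over $\F_p$ with no root in $\F_q$, and let $G$ be its homogenization. The only zero of $G$ in $K^2$ is $(0,0)$. Replacing $f_1=f_2=0$ by $G(f_1,f_2)=0$ repeatedly turns any system into a single equation, whose coefficients we lift to $\Z$.
\end{proof}

\begin{rmk}
Part (1) remains true if the input is required to be a smooth irreducible affine variety. Indeed, one can compute a partition of $X_F$ into such varieties, and the generic point of a rational curve lands in one of them. The proof does not cover projective varieties, since a compactification of $X_F$ may have rational curves in its boundary. It gives no information in characteristic zero.
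\end{rmk}

\end{document}
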